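# A global Torelli theorem for simply connected Enriques surfaces

Claude

*Autonomous unpublished manuscript*

Let $k$ be an algebraically closed field of characteristic $2$. An Enriques surface $Y$ over $k$ is simply connected when $\operatorname{Pic}^\tau(Y)$ is $\mathbb Z/2$ (the *classical* case) or $\alpha_2$. Its canonical double cover $X\to Y$ is then inseparable.

Ekedahl, Hyland and Shepherd-Barron [EHS12] constructed a period map for *K3–Enriques surfaces*, those for which $X$ is a K3 surface with rational double points (RDPs). They identified a Deligne–Mumford quotient of the marked moduli stack with an open part of a $\mathbb P^1$-bundle over a quotient of Ogus' period space. Their hypothesis excludes every surface whose cover is non-normal or has an elliptic singularity, in particular all quasi-elliptic surfaces and the exceptional surfaces of [ESB]. Normal covers have since been classified by Schröer [Sch] and Matsumoto [Ma], and Katsura and Schütt [KS24] have found normal forms in the quasi-elliptic case. We know of no period map beyond the K3 case.

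This paper removes the K3 hypothesis. We construct one explicit period space for all simply connected Enriques surfaces, prove that the period determines the surface, and find the image exactly.

**Definition.** Let $Y$ be classical and let $\tau$ generate $H^0(\omega_Y^{2})$. Locally $\tau=F\,(dx\wedge dy)^2$, and $\eta=dF/F$ is the global $1$-form of $Y$. At a simple zero $P_i$ of $\eta$ put
$$u_i=(F^3/F_{xy}^2)(P_i).$$

This does not depend on the coordinates. A general $Y$ has twelve simple zeros, and we shall see that the $u_i$ are the roots of a unique polynomial of the shape

$$
\begin{aligned}
\Pi(u)={}&p_2^8u^{12}+p_2^7u^{10}+p_2^5p_3u^9+(p_3^4+p_2^3p_3^2+p_2^4p_4)u^8+p_2(p_3^3+p_2^2p_5)u^7\\
&+(p_5^2+p_3^2p_4+p_2p_3p_5+p_2^2p_6)u^6+q_9u^5+q_8u^4+q_7u^3+q_6u^2+q_5u+q_4 .
\end{aligned}\tag{1}
$$

Dividing $\tau$ by $c$ multiplies $p_j$ and $q_j$ by $c^j$. We write $c\cdot(p,q)$ for this action. The *period* of $Y$ is the resulting point of the affine variety
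$$\mathcal P_0=\{q_4\neq0\}\subset\mathbb P(2,3,4,5,6,4,5,6,7,8,9).$$
Let $C_0\subset\mathcal P_0$ be the line on which all coordinates except $p_4,q_4$ vanish. Its point $p_4=0$ is the *vertex*.

For $\varphi\in\mathcal O(\mathcal P_0)$ let $v(\varphi)$ be the order at $\lambda=\infty$ of $\varphi$ evaluated on $\Pi(u+\lambda)$. The period space is the blow-up
$$\mathcal P=\operatorname{Proj}\bigoplus_{n\ge0}\{\varphi: v(\varphi)\ge n\}.$$
Let $C\subset\mathcal P$ be the strict transform of $C_0$.

**Theorem 0.1** (= 5.4). *The space $\mathcal P$ is a normal variety. The map $\mathcal P\to\mathcal P_0$ is an isomorphism away from the vertex, over which lies an irreducible projective divisor $\mathcal E$.*

*The period extends algebraically to all simply connected Enriques surfaces and gives a bijection*
$$\{\text{simply connected Enriques surfaces}\}/\!\cong\ \longrightarrow\ \mathcal P\smallsetminus C .$$
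*The classical surfaces correspond to $\mathcal P_0\smallsetminus C_0$, and the $\alpha_2$-surfaces to all points of $\mathcal E$ but one.*

Here "algebraically" means that the period is a separable morphism on the parameter space $H^\circ$ of §1. The theorem concerns unmarked surfaces and their coarse moduli; it does not describe the structure of the stack.

Let $\Lambda$ be the locus $p_2=p_3=p_5=q_9=0$. Let $\Sigma\subset\Lambda$ be the locus where $(p_4,p_6,q_7,q_8)=(\nu^4,\nu^6,\nu^7,\nu^8)$ for some $\nu$.

**Theorem 0.2** (= 4.6). *A classical surface fails to be K3–Enriques exactly when its period lies in $\Lambda$, which has codimension $4$. It is exceptional exactly when its period lies in $\Sigma$.*

The link with [EHS12] is Lemma 5.1. The $u_i$ give the positions of the twelve points of their non-free locus, and the orbits of $u\mapsto u+\lambda$ are the fibres of their $\mathbb P^1$-bundle. Our proof does not use the crystalline Torelli theorem, which according to [BMS26] is still open in some cases in characteristic $2$.

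Over $\mathbb C$, the modular forms on the Enriques period domain form a free algebra whose weights are twice ours, by work of Vinberg and of Wang and Williams [WW20]. The resultants in §1 are those that express the Borcherds form in [KMY]. The number $527$ in §3 is Barth and Peters' count of elliptic pencils [BP83], extended to characteristic $2$ in [BMS26]. None of these results is used in the proofs.

In §1 we use Liedtke's projective models to show that a Torelli theorem for the generic surface implies one for every surface. §2 computes periods from Weierstrass equations, and §3 proves the generic theorem. Classical surfaces are treated in §4 and $\alpha_2$-surfaces in §5.

**Notation.** The theorems are insensitive to extension of $k$, so we take $k$ uncountable. An *arc* is a point with values in $V=k'[[\varpi]]$, where $k'\supset k$ is algebraically closed. We replace $V$ by finite extensions without comment. Thus RDP families over $V$ have simultaneous resolutions [Ar74], and line bundles on the special fibre of a family of Enriques surfaces extend [EHS12, §4]. An arc in a variety is *generic* if it passes through the generic point. The notation $x^{(2)}$ means the coordinatewise square.

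## 1. Results about intersections of three quadrics

A *frame* on $Y$ is a pair $(D,\tau)$. Here $D$ generates the Lie algebra of $\operatorname{Pic}^\tau(Y)^\vee$ and is viewed as a vector field on $X$, and $\tau$ generates $H^0(\omega_Y^2)$. Then $D^2=fD$, and $f\ne0$ exactly when $Y$ is classical.

A *polarization* will mean a Cossec–Verra polarization, that is, a nef line bundle $L$ with $L^2=4$ and degree at least $2$ on every half-fibre. Liedtke [L10, §3] proves that every Enriques surface has one. He also proves that, after contraction of the curves orthogonal to $L$, the canonical cover is embedded by $L$ in $\mathbb P^5$ as the complete intersection of three invariant quadrics.

On $\mathbb P^5$, with coordinates $x,y\in k^3$, put $D_f=\sum(x_i+fy_i)\partial/\partial y_i$. The quadrics killed by $D_f$ have the basis
$$x_ix_j\ (i\le j),\qquad y_i^2,\qquad m_{ij}=x_iy_j+x_jy_i+fy_iy_j\ (i<j).$$
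Let $H\subset\mathbb A^{37}$ consist of the pairs $h=(f,E)$, where $E$ is a triple of such quadrics and the resultants $\rho$ of $E(0,y)$ and $\rho'$ of $E(fy,y)$ are non-zero. Write $H_f$ for the fibre over $f$.

The group scheme generated by $D_f$ acts freely on $X_h=\{E=0\}$. The quotients $Y_h$ form a flat Gorenstein family with an ample bundle $L$, and the norm of the residue form generates $\omega^2$. Let $H^\circ$ be the open set where $Y_h$ has at worst RDPs. For $h\in H^\circ$ the minimal resolution has $K\equiv0$ and $\chi(\mathcal O)=1$, and $|L|$ has no base points. So it is a framed polarized Enriques surface.

Let $\widetilde\Gamma$ be the group scheme over the $f$-line formed by the invertible substitutions $(x,y)\mapsto(gx,\,Nx+(g+fN)y)$ and the changes $g'\in GL_3$ of the equations. The subgroup $\Gamma$ preserving the residue form is the kernel of $\chi=\det g\det(g+fN)/\det g'$. The unit $\rho\rho'$ has character $\chi^8$.

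The surface $Y_h$ lies in the smooth fivefold $Q$, the quotient of the locus in $\mathbb P^5$ where $D_f\ne0$. The substitutions act transitively on $Q$. At the point $o$ given by $x=(1,0,0)$, $y=0$, there are local coordinates $x_2,x_3$, $w_1=y_1^2$, $w_2=m_{12}$, $w_3=m_{13}$. In them

$$y_j^2=\frac{w_j^2+x_j^2w_1}{1+f^2w_1}\quad(j=2,3),\qquad m_{23}=\frac{x_2w_3+x_3w_2+fw_2w_3+fx_2x_3w_1}{1+f^2w_1}.\tag{2}$$

**Lemma 1.1.** *(1) Every framed polarized family over $V$ comes, after contraction, from an arc in $H^\circ$. The $\Gamma$-orbits in $H^\circ$ are the isomorphism classes of framed polarized surfaces.*

*(2) The complement of $H^\circ$ has codimension at least $2$ in each $H_f$.*

*Proof.* (1) The sections of $L$ on the cover form a free module of rank $3$ over $V[D]/(D^2+fD)$, since this holds on the special fibre. Take a basis $y$ and put $x=(D+f)y$. The quadrics through the cover form a direct summand of rank $3$. They are invariant, by Liedtke's theorem on the generic fibre. The choices made are permuted by $\widetilde\Gamma$.

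(2) The triples for which $Y_h$ is singular at $o$ form an irreducible set of codimension $6$. It contains $(w_1,w_3,y_2^2+x_2x_3)$, which defines a node. So a worse singularity at $o$ imposes at least $7$ conditions, while $\dim Q=5$. ∎

The next lemma is a variant of the Matsusaka–Mumford argument.

**Lemma 1.2.** *The $\Gamma$-orbit of a point $h\in H^\circ$ is closed in $H$.*

*Proof.* A point of its closure gives a flat Gorenstein family $\mathcal Z/V$ whose generic fibre is the constant surface $(Y_h,L,\tau)$, and on which $\tau$ generates $\omega^2_{\mathcal Z/V}$. Consider the form $\tau\,(d\varpi/\varpi)^2$. It has order at most $-2$ along each component of the special fibre of the normalization of $\mathcal Z$. The inequality is strict along components that are multiple or lie in the conductor.

Let $Y$ be the minimal resolution of $Y_h$. The smooth pair $(Y_V,Y)$ has non-negative discrepancies. So the only divisor over $\varpi=0$ along which our form has a pole is $Y$ itself, and there the order is $-2$. Hence $\mathcal Z$ is normal and is isomorphic to $(Y_h)_V$ in codimension $1$. Both are then the Proj of the section ring of $L$, so the limit is isomorphic to $h$. ∎

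Put $S=\mathcal O(H)^\Gamma$ and $S_f=\mathcal O(H_f)^\Gamma$. Rescaling the frame gives $S$ a bigrading.

**Proposition 1.3.** *The ring $S$ is normal and finitely generated of dimension $12$, and $fS$ is prime. The map $H\to\operatorname{Spec}S$ is surjective, and its fibre through a point of $H^\circ$ is the orbit of that point.*

*Proof.* Normality and primality are inherited from $\mathcal O(H)$. For $f\neq0$ the group is reductive and $S[1/f]=S_1[f^{\pm1}]$. There the assertions follow from 1.2 and [GIT, App. 1]. The orbits in $H^\circ$ have dimension $25$, so $\dim S_1=11$.

Let $U\subset\widetilde\Gamma$ be the normal subgroup $g=g'=1$, with elements $\gamma_N$. The quotient is $GL_3\times GL_3$. Let $Z\to H$ parametrize the matrices $N$ such that $E\circ\gamma_N$ vanishes at the three coordinate points of the plane $y=0$. Since $\rho\ne0$, it is finite and flat of degree $8^3$.

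Over $f=0$, therefore, $U$ induces a finite flat groupoid on an affine slice that meets every orbit. So $H_0/U$ exists as an affine geometric quotient [SGA3, V.4.1]. Dividing next by the reductive part shows that $S_0$ is finitely generated of dimension $11$, and that $H_0\to\operatorname{Spec}S_0$ has the required properties.

We claim that every $\varphi_0\in S_0$ has a $2$-power in $S/fS$. Using $\rho\rho'$, we may assume that $\varphi_0$ is $\widetilde\Gamma$-invariant. Lift it to $\varphi\in\mathcal O(H)$. The function
$$\delta=(\rho/\rho')^{64}\operatorname{Nm}_{Z/H}\det(1+fN)$$
is $U$-invariant and equals $1$ on $H_0$. For large $r$ the function $\delta^r\operatorname{Nm}_{Z/H}\varphi(h\circ\gamma_N)$ is regular and $U$-invariant, and it restricts to $\varphi_0^{512}$. Geometric reductivity of $GL_3\times GL_3$ now proves the claim. So $\operatorname{Spec}S_0\to\operatorname{Spec}S/fS$ is finite and bijective, and $S/fS$ is finitely generated.

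It remains to prove finite generation of $S$. Choose a finitely generated normal subring $S'\ni f$ that has $S'[1/f]=S[1/f]$ and surjects onto $S/fS$, say with kernel $\mathfrak p$. At a closed point of $V(\mathfrak p)$, the completion of $S'$ is a $12$-dimensional domain surjecting onto the completion of $S$. The latter also has dimension $12$, because each $S/f^nS$ is noetherian and flat over $k[f]/f^n$. So the completions agree, and $f$ generates $\mathfrak p$ near $V(\mathfrak p)$.

The other components of $V(f)$ thus form a Cartier divisor in $\operatorname{Spec}S'$. Its complement is affine, with ring $S'[1/f]\cap S'_{\mathfrak p}=S$. ∎

**Lemma 1.4.** *Take an arc in $H^\circ$, and any polarization $L'$ on the minimal resolution of its geometric generic fibre. Then $L'$ is induced by another arc in $H^\circ$ with the same framed surfaces as generic and special fibres.*

*Proof.* We use the usual elementary modifications. Take a smooth model and extend $L'$ to it. Suppose that $L'\cdot G<0$ for a $(-2)$-curve $G$ in the special fibre. Contracting $G$ gives a singularity $xy=(z-r_1)(z-r_2)$ over $V$. Here $r_1\neq r_2$, because $L'$ is nef on the generic fibre.

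The other small resolution has the same framed special fibre, and on it the class of $L'$ is reflected in $G$. This lowers its degree against a fixed ample class. After finitely many steps $L'$ is therefore nef, and 1.1 applies. ∎

**Theorem 1.5.** *Let $K\subset\operatorname{Frac}S$ be a subfield containing $k$. Assume that two embeddings of $\operatorname{Frac}S$ in an algebraically closed field agree on $K$ exactly when they define isomorphic framed surfaces. Put $\mathcal R=S\cap K$.*

*Then $S$ is finite over $\mathcal R$. Points $h\in H^\circ$ and $h'\in H$ have the same image in $\operatorname{Spec}\mathcal R$ if and only if $h'\in H^\circ$ and the framed surfaces are isomorphic.*

*Proof.* A surface has countably many polarizations, so $\operatorname{Frac}S$ is finite over $K$. The conjugates of $\varphi\in S$ are its values at other polarizations of the generic surface. By 1.4 they are integral along every generic arc in $H^\circ$. The coefficients of the minimal polynomial of $\varphi$ are therefore regular on $H^\circ$, and by 1.1(2) they lie in $S$. So $S$ is finite over the normal ring $\mathcal R$, whose fraction field is $K$.

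Choose a generic arc through $h$. Suppose that $h'$ has the same image as $h$. The automorphisms of a normal closure over $K$ are transitive on the primes above a given prime of $\mathcal R$. So some conjugate of our arc in $\operatorname{Spec}S$ is centred at the image of $h'$. That conjugate comes from a change of polarization. By 1.4 and 1.3, $h'$ lies in $H^\circ$ and gives the same framed surface.

Conversely, any other polarization of the special fibre extends along the arc. It gives a second arc on which $\mathcal R$ takes the same values. ∎

## 2. Elliptic pencils with smooth half-fibres

We use the following facts from [CD89, Ch. V]. A genus $1$ pencil on a classical surface has two half-fibres, with normal bundles of order $2$, and its Jacobian $J$ is rational. A torsor and its Jacobian have the same fibre types. Torsors under a rational elliptic surface correspond bijectively to finite collections of local torsors (Ogg–Shafarevich theory). For related constructions see [Sch].

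**Lemma 2.1.** *If a torsor under $J/k((t))$ has a smooth double fibre with normal bundle of order $2$, then $J$ has good ordinary reduction. Each such $J$ has exactly one such torsor.*

*Let $\omega_J$ be the logarithmic invariant differential. The torsor has formal coordinates $\sigma$ and $r-1$ in which $t=\sigma^2/r$ and $\omega_J=d\sigma/\sigma$.*

*Proof.* The half-fibre defines a $\mu_2$-cover on which $t=s^2$. Its special fibre is a non-trivial $\mu_2$-torsor over an elliptic curve, so is an ordinary elliptic curve. Hence $J$ has good ordinary reduction and the cover is $J\otimes k[[s]]$.

Let $\partial$ be dual to $\omega_J$, so that $\partial^2=\partial$. The action is generated by a vector field $s\partial_s+h(s)\partial$, with $h(0)\ne0$ and $sh'+h^2=h$. Thus $(h+1)ds/s$ is regular and fixed by the Cartier operator, so is the logarithmic differential of a unit. The formal group of $J$ is $\widehat{\mathbb G}_m$, with coordinate $\xi$ say, and translation by that unit makes $h=1$.

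This gives uniqueness and existence. The invariants are $\sigma=s\xi$ and $r=\xi^2$. ∎

Consider a pencil with smooth half-fibres $F_0,F_1$. Put them at $t=0,1$, and put the zero of the linear Weierstrass coefficient $a_1$ at $\infty$. Write $u=t^2+t$. The usual changes of variable bring $J$ uniquely to the form
$$y^2+xy+a\,tu\,y=x^3+m\,t\,x^2+s\,u^2x+a_6(t),\qquad \deg a_6\le6.$$
Its discriminant is $\Delta=\Delta_0(u)+t\Delta_1(u)$, where
$$
\begin{aligned}
\Delta_0&=a^4(u^6+u^5)+(a^3+s^2)u^4+d_3u^3+d_2u^2+d_1u+d_0,\\
\Delta_1&=(a^4+a^3)u^4+a(s+ma+a^2)u^3+g_2u^2+g_1u+g_0 .
\end{aligned}
$$
We use $w=(a,s,m,d_i,g_i)\in\mathbb A^{10}$ as coordinates.

Let $W\subset\mathbb A^{10}$ be the set where $\Delta(0)\Delta(1)\ne0$ and the equation is minimal. Minimality fails only if $\Delta$ is constant and $m=0$. By 2.1 each $w\in W$ determines a unique torsor $Y_w$ with smooth double fibres at $0$ and $1$.

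The form $\Omega=dt\wedge\omega_J$ vanishes simply along $F_0$ and $F_1$, and has a simple pole along the fibre at $\infty$. So $\Omega/t$ has divisor $F_1-F_0$, the surface $Y_w$ is classical Enriques, and $\tau_w=\Omega^2/u$ generates $\omega^2$. Its $1$-form is $\eta=dt/u$. The zeros of $\eta$ are the singular points of the simple fibres.

Note that $\Delta=a^4t^{12}+a^3t^9+\cdots$. Let $e_j$ denote the elementary symmetric functions. Taking the roots $t_i$ of $\Delta$ gives a bijection between the $w$ with $a\neq0$ and the unordered $12$-tuples with $e_1=e_2=0\neq e_3$.

**Lemma 2.2.** *For general $w$, the pair $(Y_w,\tau_w)$ has $u_i=t_i^2+t_i$ and $\Pi(u)=\Delta(t)\Delta(t+1)$. Its coordinates $(p,q)$ are polynomials in $w$. They define a finite map $\pi:\mathbb A^{10}\to\mathbb A^{11}$ whose image misses the origin.*

*Proof.* Write the Weierstrass equation as $G=0$. Near a node of a fibre, $\Omega=dx\wedge dy/G_t$, so $F=1/(uG_t^2)$. At the node $t_{xy}=G_{xy}/G_t=1/G_t$. Hence there
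$$(F_{xy}/F)\,dx\wedge dy=\Omega/u,\tag{3}$$
and $u_i=u(t_i)$.

Now expand $\Delta(t)\Delta(t+1)=\Delta_0^2+\Delta_0\Delta_1+u\Delta_1^2$ and compare with (1). Put $n=m+1$ and $e=g_1+g_2+d_3+s+m^2+n^3$. The terms of degree at least $7$ give
$$
\begin{aligned}
p_2&=a,& p_4&=g_2+s^2+n^4+a(s+n^2)+ma^2,\\
p_3&=s+na,& p_5&=d_3+s^2+n^2s+ae+ma^2 .
\end{aligned}
$$
Modulo $a^3$, the coefficient of $u^6$ is $d_3^2+s^2g_2+asd_3+a^2md_3$. This agrees with $p_5^2+p_3^2p_4+p_2p_3p_5$ modulo $a^2$. So $p_6$ is a polynomial, and
$$p_6\equiv e^2+se+d_3+s^2+n^3s+n^2(g_2+s^2+n^4)\pmod a.$$

Suppose that $(p,q)$ is integral at a valuation. Then so is $\Delta$, by Gauss' lemma. Hence $a,s,d_i,g_i$ are integral, and so is $m$, by the formula for $p_4$. Thus $\pi$ is finite. Finally, if $\Delta=0$ then $p_4=m^4+1$ and $p_6=m^4$, which cannot both vanish. ∎

**Lemma 2.3.** *Let $\mathcal Y/V$ be a smooth family with special fibre $Y_w$. Then its generic fibre is $Y_{\tilde w}$ for some $\tilde w\in W(V)$ reducing to $w$, and $\tau_{\tilde w}$ reduces to $\tau_w$.*

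*Proof.* Since $h^1(\mathcal O(F_j))=0$, the half-fibres extend, and so does the pencil.

Away from $t=0,1$, the map $\mathcal Y\to\mathbb P^1_V$ has sections through its smooth locus, étale locally on the base. They define Weierstrass models compatible with base change. These glue to a model of the Jacobian, since the transition maps preserve the invariant differential and so are integral over a normal base.

The zeros of $\eta$ stay away from the half-fibres. So the Jacobian is an elliptic curve over a punctured neighbourhood of each closed point $t=0,1$. It extends over that point, by purity applied to its $3$-torsion.

As $H^1(\mathbb P^1_V,\mathcal O(i))=0$ for $i\ge0$, there is a global Weierstrass equation. We bring it to normal form over $V$. ∎

## 3. Periods of the generic surface

Suppose that $Y$ is classical and that $\eta$ has twelve simple zeros $P_i$. Let $L$ be a line bundle with cocycle $g_{ab}$. Since $H^0(\omega)=H^1(\omega)=0$, there are unique local $2$-forms $\sigma_a$ with $\eta\wedge d\log g_{ab}=\sigma_a+\sigma_b$. Define
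$$\theta_i(L)=\frac{\sigma_a}{(F_{xy}/F)\,dx\wedge dy}(P_i).$$
This gives a homomorphism $\theta:\operatorname{Pic}Y\to k^{12}$. Put $\mathbf 1=(1,\dots,1)$.

**Lemma 3.1.** *(1) If $\theta(L)=0$, then the class of $L$ lies in $2\operatorname{Num}Y$.*

*(2) If $G$ is a rational curve, then $\theta(G)\in\mathbb F_2^{12}$.*

*(3) If $Y=Y_w$, then $\theta(F_1)=(t(P_i))_i$ and $\theta(F_0)=\theta(F_1)+\mathbf 1$. In particular $\theta(K_Y)=\mathbf 1$.*

*Proof.* (1) We can write $\sigma_a=\eta\wedge\alpha_a$. Then $d\log g_{ab}+\alpha_a+\alpha_b$ is a cocycle in $\mathcal O\eta$. As $H^1(\mathcal O)=0$, the class $c_1(L)$ vanishes in $H^1(\Omega^1)$. So all intersection numbers of $L$ are even, and $\operatorname{Num}Y$ is unimodular.

(2) Let $g$ be a local equation of $G$. Put $\delta=F_y\partial_x+F_x\partial_y$, so that $\delta^2=F_{xy}\delta$. The form $\eta$ vanishes on the normalization of $G$, so $\delta g=cg$ with $c$ regular. Then $\theta_i=(c/F_{xy})(P_i)$. Applying $\delta$ again gives $c^2=F_{xy}c$ at $P_i$.

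(3) Let $g_a$ be local equations of $F_0$. By 2.1 the forms $\eta\wedge d\log g_a+\Omega/t$ are regular, so they are the $\sigma_a$. By (3), $\theta_i(F_0)=t(P_i)+1$. The case of $F_1$ is symmetric. ∎

Now let $w$ be the geometric generic point of $W$. Put $Y=Y_w$, with $\tau$ a generic multiple of $\tau_w$.

The space $M=\{e_1=0\}/\langle\mathbf 1\rangle$ has dimension $10$. It carries the non-degenerate quadratic form $e_2$, whose polar form is $\langle t,t'\rangle=\sum t_it_i'$. Put $z=(p_2u_i)_i$, so that $e_2(z)=p_2$. Let $\Phi$ be squaring followed by reflection in $z$:
$$\Phi(t)=t^{(2)}+\langle t^{(2)},z\rangle z/p_2 .$$
By Lang's theorem the fixed points $M^\Phi$ form an $\mathbb F_2$-structure on the quadratic space $M$.

**Proposition 3.2.** *Every half-fibre $F$ of $Y$ is smooth. Taking $F$ as $F_1$ identifies $(Y,\ell_F\tau)$ with some $(Y_{w_F},\tau_{w_F})$, where $\ell_F=\langle\theta(F),z\rangle$.*

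*The vectors $\theta(F)$ span $M^\Phi$. They are exactly the solutions $t$ of*
$$e_1(t)=e_2(t)=0,\qquad t_i^2+t_i=\ell u_i\ \text{ for some }\ell\ne0.\tag{4}$$

*Proof.* By 3.1, $\theta$ embeds $\operatorname{Num}Y/2$ in the quotient of its target by $\mathbb F_2\mathbf 1$. So $\theta(\operatorname{Pic}Y)$ has order $2^{11}$.

The variety $e_1=e_2=0$ is irreducible, so $\Delta$ has Galois group $\mathfrak S_{12}$. By the uniqueness of $Y_w$, the subspace $\theta(\operatorname{Pic}Y)\cap\mathbb F_2^{12}$ is $\mathfrak S_{12}$-stable. If it were larger than $\mathbb F_2\mathbf 1$, it would contain all $2^{11}$ vectors of even weight. That is impossible, since $\theta(F_1)\notin\mathbb F_2^{12}$.

Hence every rational curve on $Y$ has class in $2\operatorname{Num}Y$. So there are no $(-2)$-curves and no singular half-fibres. Each of the $527$ non-zero isotropic vectors of $\operatorname{Num}Y/2$ lifts to a primitive isotropic class, and so is the class of a half-fibre.

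In any of these pencils the fibre at $\infty$ is smooth. Indeed $a_1$ vanishes there, so a singular point would be a degenerate zero of $\eta$. The $u_i$ are distinct, so by (3) the coordinates of $\theta(F)$ are the twelve roots of the discriminant. Therefore $\theta(F)$ solves (4).

For any solution, applying $e_2$ to $t^{(2)}=t+\ell u$ gives $\ell=\langle t,z\rangle$, and hence $\Phi(t)=t$. Since the $u_i$ are not all equal, $t$ is non-zero in $M$, and its class determines it up to $\mathbb F_2\mathbf 1$. A non-degenerate quadratic form on $\mathbb F_2^{10}$ has at most $527$ non-zero isotropic vectors, and they span. So the half-fibres account for all solutions. ∎

**Theorem 3.3.** *The field $K=k(f,p,q)$ is purely transcendental of degree $12$ and satisfies the hypothesis of 1.5. Moreover $k(H)$ is separable over $K$.*

*Proof.* Since (4) has finitely many solutions, the eleven coordinates of $(Y,\tau)$ are algebraically independent. They are invariant rational functions on $H_1$. So $(Y,\tau)$, with any polarization, lies over the generic point of $\operatorname{Spec}S_1$.

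Any other generic pair is thus of the form $(Y_{w'},\tau_{w'}/\ell)$. If it has the same $u_i$, then the roots of its discriminant solve (4). By 3.2, $w'=w_F$ and $\ell=\ell_F$ for some $F$. So the pairs are isomorphic.

For separability, take a first order deformation of a general $(Y,\tau)$. It is given by vector fields $\nu_{ab}$ and local forms $(1+\epsilon g_a)\tau$, with $g_a+g_b=\eta(\nu_{ab})$. It multiplies $u_i$ by $1+\epsilon g_a(P_i)$. If the $u_i$ do not move, then $g_a\in\eta(T_Y)$, and we may assume $g_a=0$. Then $\nu_{ab}$ is a cocycle in $\ker\eta\cong\omega^{-1}$, whose $H^1$ vanishes. So the kernel of the derivative of $(p,q)$ on $H_1$ is tangent to the orbit, and the derivative has rank $11$. ∎

## 4. From periods to classical surfaces

We now have the ring $\mathcal R$ of 1.5. Write $\mathcal R[1/f]=R[f^{\pm1}]$, where $R=S_1\cap k(p,q)$. Put $R'=k[p,q][q_4^{-1}]$. We also write $\Lambda,\Sigma,C_0$ for the corresponding cones in $\operatorname{Spec}R'$.

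**Proposition 4.1.** *Every point of $\operatorname{Spec}R'$ outside $\Sigma\cup C_0$ is $\ell\cdot\pi(w)$ for some $\ell\ne0$ and $w\in W$.*

*Proof.* We have $q_4=\Delta(0)\Delta(1)$, and non-minimal equations map into $C_0$. So it is enough to find $w\in\mathbb A^{10}$.

For the generic surface put $\xi_j=\langle z,\Phi^jz\rangle$ and $\psi_j=\sum z_i^j$. The definition of $\Phi$ gives
$$\xi_1=\psi_3,\qquad \xi_2=\psi_5+\xi_1^3/p_2^2,\qquad \xi_3=\psi_9+\xi_1^4\psi_5/p_2^4+\xi_1\xi_2^2/p_2^2 .$$
With $e_j=e_j(z)$, Newton's formulae give
$$\psi_3=e_3,\qquad \psi_5=e_5+e_2e_3,\qquad \psi_9=(e_2^2+e_4)\psi_5+e_2e_3e_4+e_2e_7+e_3^3+e_3e_6+e_9 .$$
Reading the $e_j$ from (1), we obtain
$$\xi_1=p_3,\qquad \xi_2=p_5+p_2p_3,\qquad \xi_3=q_9+p_2q_7+p_3p_6+p_4p_5+p_3^3+p_2^2\xi_2 .$$
On the other hand, ten of the $\ell_F$ are the coordinates of $z$ in a basis of $M^\Phi$. So $p_2=e_2(z)$ and the $\xi_j$ are polynomials in the $\ell_F$ over $\mathbb F_2$, without constant term.

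Take a generic arc through a point outside $\Lambda$. By these identities, some $\ell_F$ does not tend to $0$. Then $\pi(w_F)=\ell_F^{-1}\cdot(p,q)$ is integral. By 2.2, $w_F$ is integral and $\ell_F$ is a unit. Their reductions are the required $w$ and $\ell$.

For a point of $\Lambda$ take $a=s=d_3=g_2=0$. Then
$$p_4=m^4+1,\qquad p_6=g_1^2+m^4,\qquad q_8=d_2^2,\qquad q_7=g_1^2+d_2g_1,$$
$$q_6=d_1^2+d_2g_0+d_1g_1,\qquad q_5=g_0^2+d_1g_0+d_0g_1,\qquad q_4=d_0^2+d_0g_0 .$$
The last three equations can always be solved for $d_1,g_0,d_0$, since their quadratic parts have no common non-trivial zero. The first four can be solved when $q_7^2=\zeta^2+q_8\zeta$, where $\zeta=p_6+p_4+1$. For the point $\ell^{-1}\cdot(p,q)$ this condition reads
$$\ell^{14}+(p_4^2+q_8)\ell^6+(p_6^2+p_4q_8)\ell^2+(p_6q_8+q_7^2)=0.$$
It has a non-zero root unless the point lies in $\Sigma$. ∎

**Theorem 4.2.** *$R=k[p_2,\dots,p_6,q_4,\dots,q_9][q_4^{-1}]$.*

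*Proof.* The rings $R$ and $R'$ are normal and have the same fraction field. Let $O$ be the complement of $\Sigma\cup C_0$ in $\operatorname{Spec}R'$.

Given $\ell\cdot\pi(w)\in O$, choose a generic arc in $H_1$ through $(Y_w,\tau_w/\ell)$. Every element of $R$ is integral along it, and by 2.3 its coordinates $(p,q)$ tend to the given point. So no element of $R$ has a pole along a divisor of $\operatorname{Spec}R'$. That is, $R\subset R'$.

The same arc shows that the birational map $O\to\operatorname{Spec}R$ sends $\ell\cdot\pi(w)$ to the point defined by $(Y_w,\tau_w/\ell)$. A surface has countably many pencils, so by 1.5 the fibres are countable. By Zariski's main theorem the map is an open immersion.

The norm of $\rho\rho'$ is a homogeneous unit of $R$ of non-zero weight. As a unit of $R'$ it is a constant times a power of $q_4$. So $R$ and $R'$ have the same units.

Next, every prime divisor of $\operatorname{Spec}R$ is the zero set of a function. To see this, take a prime divisor above it in $\operatorname{Spec}S_1$. This is dominated by a divisor of $H_1$, since otherwise a function with poles only along it would lie in $S_1$. The equation of that divisor is a semi-invariant. A power of it becomes invariant after multiplication by a power of $\rho/\rho'$, and we take the norm down to $R$.

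A divisor missing $O$ would therefore give a unit of $R'$ that is not a unit of $R$. So there is none, and $R=\mathcal O(O)=R'$. ∎

Thus $\Pi$ is defined for every classical pair $(Y,\tau)$, and $(p,q)$ determines the pair.

**Corollary 4.3.** *For every classical $(Y,\tau)$ we have $\Pi(u)=q_4\prod(1+u/u_i)$, where the product runs over the simple zeros of $\eta$.*

*Proof.* Specialize from the generic surface. Each simple zero is the limit of exactly one zero. At every other zero the function $F_{xy}^2/F^3$ vanishes. ∎

To fill in $\Sigma$ we need two sets of results.

* By [KS24, Thms 1.1, 1.2 and §§7–8], the equation
$$y^2+t^2b_1y=tx^4+t^3b_0x^2+t^3b_2x+t^3(1+t)^4,\qquad \deg b_i\le i,\quad (b_1,b_2)\ne0,$$
defines a classical quasi-elliptic Enriques surface. Suppose that $b_1$ has a root other than $0,\infty$, that $b_1\mid b_2$, and that $b_1^7\mid(b_1^2t+b_0^2t^2)b_1^4+b_2^4$. Then there is a simple fibre of type $\widetilde E_7$.
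* By [ESB, Thms A, B and §3], such a fibre makes the surface exceptional. A classical surface is exceptional exactly when $H^0(T_Y)\neq0$. Every elliptic pencil on an exceptional surface has a reducible half-fibre.

**Proposition 4.4.** *Every point of $\Sigma$ other than the vertex is the period of an exceptional surface.*

*Proof.* We first put these surfaces in a flat family. Divide the punctured cone
$$z^2+s_0s_1b_1z=\xi^4+b_0s_0^2s_1^2\xi^2+s_0s_1b_2\xi+s_0^8+s_1^8,\qquad b_i=b_i(s_0^2,s_1^2),$$
by $\mathbb G_m\times\mu_2$, where $s_0,s_1,\xi,z$ have weights $(1,0),(1,1),(2,1),(4,1)$. The action is free except at $s_0=s_1=0$, where the quotient has a node. So the quotient is Gorenstein, and the square of the residue form trivializes $\omega^2$.

On $s_0=1$, the functions $t=s_1^2$, $x=s_1\xi$, $y=s_1^3z$ make the quotient birational to the Enriques surface above. Hence it has only RDPs. It follows that periods specialize along arcs in the space of the $b_i$.

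Consider the irreducible family
$$b_1=c_0+c_1t,\qquad b_2=b_1(l_0+l_1t),\qquad b_0^2=c_0c_1,\qquad (c_1l_0+c_0l_1)^4=(c_0c_1)^3 .$$
Its general member has a simple $\widetilde E_7$ fibre, so is not a $Y_w$. By 4.1 and 4.2 its period lies in $\Sigma\cup C_0$. In particular $\deg\Pi\le4$.

On $s_0=1$ use the invariants $\alpha=s_1/\xi$, $\beta=z/\xi$ and $r=\xi^{-2}$. The equation and the form become
$$G=\beta^2+c_0\alpha\beta+c_0l_0\alpha+r+r^{-1}+O(\alpha^2)=0,\qquad \tau=r^{-3}(d\alpha\wedge d\beta/G_r)^2 .$$
So $\eta=dr/r$ has two simple zeros, at $\alpha=0$, $\beta=l_0$, $r+r^{-1}=l_0^2$. There $1/u_i=c_0^2r$. The symmetry $s_0\leftrightarrow s_1$ gives two more, and by 4.3
$$\Pi/q_4=(1+c_0^2l_0^2u+c_0^4u^2)(1+c_1^2l_1^2u+c_1^4u^2).$$
So the periods of this family and of its specializations lie in $\Sigma$. All these surfaces are exceptional, by semicontinuity.

A point of $\Sigma$ is determined by $\Pi$; normalize it by $q_4=1$. If $q_8\ne0$, factorize $\Pi$ as displayed. The relation $q_7^8=q_8^7$ is then the equation of our family. If $q_8=0$, use the specializations of the members with $c_1=l_1=0$. These have $b_0=0$, arbitrary constants $(b_1,b_2)\neq0$, and $\Pi=1+b_2^2u+b_1^4u^2$. ∎

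For $h\in H$ let $B$ be the $3\times3$ matrix of coefficients of the $m_{ij}$. The polar parts of the conics $E(0,y)$ have matrix $fB$. So
$$j=(\det B)^4/\rho$$
is $\widetilde\Gamma$-invariant, and $f^{12}j$ does not depend on the frame. If $E$ has no terms $x_ix_j$, then $X_h$ contains the plane $y=0$, so $h\notin H^\circ$. On these points $j$ is non-constant, for each value of $f$.

**Theorem 4.5.** *The period is a bijection from the isomorphism classes of classical Enriques surfaces onto $\mathcal P_0\smallsetminus C_0$.*

*Proof.* Injectivity follows from 1.5 and 4.2. By 1.5 the complement of the image is the image of $H_1\smallsetminus H^\circ$, which is closed. It lies in $C_0$, by 4.1 and 4.4. It is infinite, because $j$ is non-constant on $H_1\smallsetminus H^\circ$ and $S_1$ is finite over $R$. So it is $C_0$. ∎

**Corollary 4.6.** *Let $Y$ be classical.*

*(1) If its period lies in $\Lambda$, then $X$ is not normal. Otherwise $X$ is an RDP K3 surface. Its singularities are $12A_1$, $8A_1+D_4$, $6A_1+D_6$ or $5A_1+E_7$, according as the first non-zero term of the sequence $p_2,p_3,p_5,q_9$ is $p_2$, $p_3$, $p_5$ or $q_9$.*

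*(2) $Y$ is exceptional if and only if its period lies in $\Sigma$.*

*Proof.* By [Ma, Thm 1.4], these four configurations are the only possibilities when $X$ is normal. When $X$ is not normal, $\eta$ has at most four isolated zeros [ESB, §2]. By 4.3 the number of simple zeros is $\deg\Pi$, which proves (1). Part (2) follows from 4.1, 4.4 and 4.5. ∎

## 5. Periods of $\alpha_2$-surfaces

We begin by making explicit the pencil of vector fields used in [EHS12]. Let $Y$ be classical, with $X$ of type $12A_1$. Then $H^0(T_X)$ has dimension $2$. The quotient by any nowhere vanishing vector field is an Enriques surface with canonical cover $X$ ([EHS12, §§3, 7], [Ma, Thm 1.4]).

**Lemma 5.1.** *There is a basis $D_0,D_1$ of $H^0(T_X)$ with $Y=X/D_1$ and $(D_0+\epsilon D_1)^2=\epsilon(D_0+\epsilon D_1)$.*

*The field $D_0+\epsilon D_1$ vanishes somewhere exactly when $\epsilon^{-2}$ is one of the $u_i$. For every other $\epsilon\ne0$ the quotient has invariants $u_i+\epsilon^{-2}$, up to a common factor.*

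*Proof.* Locally $X$ is given by $\zeta^2=F$. Put
$$D_1=\zeta\partial_\zeta,\qquad D_0=\zeta^{-3}(F_y\partial_x+F_x\partial_y)+(F_{xy}/F)\partial_\zeta .$$
On $\mathcal O_Y$, the field $D_0$ is the global derivation $g\mapsto dg\wedge\eta/\sqrt\tau$. It is the only extension of this derivation whose square kills $\mathcal O_Y$, so it is globally defined. One has $D_0^2=0$, $D_1^2=D_1$ and $[D_1,D_0]=D_0$.

The two fields are independent except above the $P_i$, where $D_1=\sqrt{u_i}\,D_0$. The multiples of $D_0$ are the only fields of square zero, so this relation characterizes the $u_i$ up to a factor. Now apply it to $D_1+\epsilon^{-1}D_0$. ∎

**Proposition 5.2.** *The valuation $v$ is centred at the vertex of $\mathcal P_0$. It is proportional to the restriction of the $f$-adic valuation of $\mathcal R$.*

*Proof.* The substitution $u\mapsto u+\lambda$ in (1) fixes $p_2$ and $p_3$. It gives $p_4,p_5,p_6$ degrees at most $4,5,10$ in $\lambda$, and gives $q_j$ degree at most $16-j$. The degree of $q_4$ is exactly $12$. Every coordinate other than $q_4$ thus has degree less than three times its weight. This proves the first statement.

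Apply 5.1 to the generic classical surface. The quotient by $D_0+\epsilon D_1$ is a smooth family over the ring of power series in $\epsilon$. Scale its frame generically. We obtain an arc in $\operatorname{Spec}\mathcal R$ that induces a multiple of $v$, and whose centre lies in $V(f)$.

The special fibre $X/D_0$ determines $X$. So it determines the $u_i$ up to order and affine transformations, which is $9$ parameters. The frame supplies $2$ more. The centre is therefore the generic point of the irreducible $11$-dimensional divisor $V(f)$. ∎

**Lemma 5.3.** *Every point $h\in H_0\smallsetminus H^\circ$ is a limit of points of $H\smallsetminus H^\circ$ with $f\neq0$.*

*Proof.* Normalize the equations as $E_i=y_i^2+B_i(m)+c_i(x)$, and write $E_\lambda=\sum\lambda_iE_i$. We shall reach one of the following cases by a change of coordinates.

* (a) $Y_h$ has embedding dimension at least $4$ at $o$.
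* (b) Some $E_\lambda\neq0$ is a square.
* (c) $B=0$.
* (d) $X_h$ contains the plane $y=0$.
* (e) $Y_h$ is singular along the line $x_2=0$, $y=0$.

In each case, keeping the coefficients fixed and varying $f$ gives points outside $H^\circ$. For (a) and (e) this follows from (2). In (b) and (d) the cover is not integral. In (c) the surface has degree $4$ over the $x$-plane and is obtained by extracting square roots, so it is non-reduced or rational.

Assume then that (b) and (c) fail, and that the embedding dimension is everywhere at most $3$. View $Y_h$ inside the tangent bundle of the $x$-plane, whose points are the pairs $(x,\,y\bmod x)$. Define vectors $\beta_\lambda,\gamma_\lambda$, linear in $\lambda$, by requiring that $B_\lambda(m)=\det(\beta_\lambda,x,y)$ and that $c_\lambda$ have polar form $\det(\gamma_\lambda,\cdot,\cdot)$. At a singular point of $Y_h$, some $E_\lambda$ has zero differential on $Q$. This says that
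$$\beta_\lambda\wedge x=0,\qquad \beta_\lambda\wedge y=\gamma_\lambda\wedge x,\qquad \lambda\cdot x^{(2)}=0.\tag{5}$$

*Isolated singularities are RDPs.* Move the point to $o$, with $E_\lambda=E_3$. Then $E_1$ eliminates $w_1$. The equation $E_2$ has a linear part $l\ne0$ in $x_2,x_3,w_2,w_3$, and
$$E_3=w_3^2+x_3^2w_1+b(x_2w_3+x_3w_2)+c_3(x_2,x_3).$$
If the polar form of $E_3$ is non-zero on $l=0$, the singularity has type $A$.

Otherwise $b=0$, the form $c_3$ is not a square, and $l$ involves only $x_2,x_3$. Let $x'$ be a second linear form in these two variables. The equation $E_2=0$ reads $l=w_2^2+x'(\cdots)+\text{terms of order}\ge3$. So $E_3$ has quadratic part $z^2$ for a coordinate $z$, and modulo $z$ its cubic part is $x'(cw_2^2+x'(\cdots))$ with $c\neq0$. This is not a cube, so the singularity has type $D$ [Li69, §24].

*Singular curves.* It follows that $Y_h$ is singular along an irreducible curve $G$. The curve $G$ is finite over the $x$-plane.

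Suppose that $\beta_\lambda=0$ along $G$. Then $x$ is proportional to $\gamma_\lambda$. Since $x$ moves, $\ker\beta$ has dimension $2$. On this kernel $\gamma$ is injective and $\lambda\cdot\gamma_\lambda^{(2)}$ vanishes identically. That makes two planes in dual $3$-dimensional spaces orthogonal, which is absurd.

So by (5), $G$ is traced by $(x,y)=(\beta_\lambda,\gamma_\lambda)$ as $\lambda$ runs over a component of the cubic $\lambda\cdot\beta_\lambda^{(2)}=0$. In particular $\beta$ has rank at least $2$.

If the rank is $3$, the cubic is smooth, and $G$ is the graph of a linear map $y=Nx$ over a plane cubic. If the rank is $2$, the cubic is singular at $\ker\beta$, so $G$ maps birationally onto a line. It is then a section of $T_{\mathbb P^2}$ over that line, and every such section is again of the form $y=Nx$.

Translate $y$ so that $N=0$. Then $c(x)=\kappa x^{(2)}$ on the cubic or the line, where $\kappa$ is regular and hence constant. Translating $y$ by $\sqrt\kappa\,x$ makes $\kappa=0$. After a linear change of coordinates we are in case (d) or (e). ∎

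**Theorem 5.4.** *The space $\mathcal P$ is a normal variety, projective over $\mathcal P_0$ and isomorphic to it away from the vertex. The fibre $\mathcal E$ over the vertex is an irreducible divisor.*

*The period is a separable morphism $H^\circ\to\mathcal P$. It induces a bijection from the isomorphism classes of simply connected Enriques surfaces onto $\mathcal P\smallsetminus C$. The $\alpha_2$-surfaces correspond to $\mathcal E$ with the single point $\mathcal E\cap C$ removed.*

*Proof.* Let $\mathcal R^0\subset\mathcal R$ be the part of weight zero for the scaling of $\tau$. By 4.2 and 5.2,
$$\mathcal R^0=\bigoplus_{n\in\mathbb Z}\{\varphi\in\mathcal O(\mathcal P_0):\operatorname{ord}_f\varphi\ge n\}\,f^{-n}$$
is, up to regrading, the extended Rees algebra of $v$. It is normal and finitely generated, and $f$ is prime in it. This gives the assertions about $\mathcal P$ and $\mathcal E$.

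The points of $\mathcal P$ are the orbits in $\operatorname{Spec}\mathcal R^0$ under scaling of $D$, with two omissions. One is the orbit with $f\ne0$ over the vertex, and no point of $H^\circ$ maps to it, by 4.5. The other is the unique fixed point, which has $f=0$. If a point of $H^\circ$ mapped to that, then by 1.5 all rescalings of $D$ would be induced by automorphisms of $Y$. This is impossible, since $\operatorname{Aut}(Y)(k)$ is countable.

So $H^\circ\to\mathcal P$ is a morphism. It is separable by 3.3, and its fibres are the isomorphism classes by 1.5. The $\alpha_2$-surfaces are those that map to $\mathcal E$.

The image outside $\mathcal E$ is given by 4.5. Since $C_0$ is a smooth curve, $C$ meets $\mathcal E$ in one point. By 1.3 every point of $\mathcal E$ comes from some $h\in H_0$. If $h\notin H^\circ$, then that point lies on $C$, by 5.3 and 4.5.

Finally, take $h\in H_0$ with $j(h)\neq0$ and with no terms $x_ix_j$. Its image in $\operatorname{Spec}\mathcal R^0$ is not fixed, because $j$ has non-zero weight under scaling of $D$ and $S$ is finite over $\mathcal R$. So it defines a point of $\mathcal E$. By 1.5 this point is not the period of an Enriques surface, and it must therefore be $\mathcal E\cap C$. ∎
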